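\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremA}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Rop}{\mathcal{R}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[Brin's holonomy conjecture and the curvature operator]{Brin's holonomy conjecture for manifolds with nonpositive curvature operator}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the frame flow of a closed, oriented, negatively curved $n$-manifold with holonomy group $SO(n)$ and nonpositive curvature operator is ergodic and Bernoulli. This establishes Brin's holonomy conjecture for these manifolds, in even dimensions and in dimension $7$, with no pinching assumption. We prove the same for metrics that have constant curvature on some open set. In dimensions $4$ and $4m+2$ we also prove the conjecture for strictly $2/11$-pinched metrics, which goes below the quarter-pinching threshold. In each case, H\"older potentials that are constant on fibers have unique equilibrium measures.
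\end{abstract}

\maketitle

\section{Introduction}

The \textit{frame flow} of an oriented Riemannian $n$-manifold $M$ moves an orthonormal frame by parallel transport along the geodesic tangent to its first vector. It acts on the bundle $FM$ of oriented orthonormal frames, preserves a smooth measure, and is an extension by $SO(n-1)$ of the geodesic flow on the unit tangent bundle $SM$. If $M$ is closed and negatively curved, the geodesic flow is Anosov and therefore ergodic. The frame flow is only partially hyperbolic, and it can fail to be ergodic.

The one known cause of failure is \textit{holonomy}. A parallel tensor, such as the complex structure of a K\"ahler metric, gives functions on $FM$ that are constant along orbits. In 1982 Brin made two conjectures about closed negatively curved manifolds \cite[Conjectures 2.6 and 2.9]{Brin82}. The first says that the frame flow is ergodic and Bernoulli if the curvature is strictly $1/4$-pinched. The second and stronger one, the \textit{holonomy conjecture}, says that this holds whenever the holonomy group is $SO(n)$.

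Brin and Gromov proved ergodicity for all odd $n\neq 7$ \cite{BG}, and Zhang and Zhang recently proved it in all dimensions under strict quarter pinching \cite{ZZ}. The holonomy conjecture is open for even $n$ and for $n=7$. Our main result proves it under a sign condition that places no restriction on the ratios of sectional curvatures. We write $\Rop$ for the curvature operator on bivectors, which is positive on the round sphere.

\begin{theoremA}\label{main}
Let $M$ be a closed, connected, oriented Riemannian manifold of dimension $n\geq 4$ which is negatively curved or, more generally, has Anosov geodesic flow. Suppose that its holonomy group is $SO(n)$ and that one of the following holds:
\begin{enumerate}
\item[(a)] $\ip{\Rop\xi}{\xi}\leq 0$ for every bivector $\xi$;
\item[(b)] $n\neq 7,8$, and $\ip{\Rop\xi}{\xi}\leq 0$ whenever $\xi$ is a sum of two decomposable bivectors.
\end{enumerate}
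Then the frame flow is ergodic and Bernoulli for the smooth measure. Moreover, every H\"older potential on $FM$ that is constant on the fibers of $FM\to SM$ has exactly one equilibrium measure, and this measure is Bernoulli and fully supported.
\end{theoremA}

Some remarks on the hypotheses are in order. First, complex hyperbolic manifolds satisfy (a), so the holonomy assumption is needed. It is automatic if $\Rop$ is negative definite at one point. Second, (a) holds for every negatively curved metric whose curvature operator has a basis of decomposable eigenvectors. This includes all locally conformally flat ones. It also includes the branched cover metrics of Gromov and Thurston \cite{GT}. For each $n\geq4$ and $\delta>0$, some of their manifolds carry no $\delta$-pinched metric at all, so no pinching criterion covers them all. Third, in nonpositive curvature the inequality in (b) amounts to
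\[
R_{1234}^2\leq K_{12}K_{34}
\]
for all orthonormal $4$-frames, where $K_{ij}$ denotes sectional curvature.

Theorem~\ref{main} does not contain the quarter-pinching theorem. In half of the even dimensions, a second argument improves that theorem directly. Call $M$ \textit{pointwise $\delta$-pinched} if the sectional curvatures at each point $x$ lie in an interval $[-a(x),-\delta a(x)]$ with $a(x)>0$.

\begin{theoremA}\label{pinched}
Let $M$ be a closed, connected, oriented, negatively curved $n$-manifold with $n=4$ or $n=4m+2$, $m\geq1$. Suppose that
\begin{equation}\label{three}
|R_{1234}|<3|K_{12}|
\end{equation}
for all orthonormal $4$-frames. This holds if $M$ is pointwise $\delta$-pinched with $\delta>2/11$. Then either a finite Riemannian cover of $M$ is K\"ahler, or the conclusions of Theorem~\ref{main} hold. In particular, they hold if the holonomy group is $SO(n)$.
\end{theoremA}

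Our third criterion is local. Apart from negative curvature, it asks nothing of the metric outside an arbitrarily small ball.

\begin{theoremA}\label{local}
Let $M$ be a closed, connected, oriented, negatively curved manifold of dimension $n\geq4$ whose curvature is constant on a nonempty open set. Then the conclusions of Theorem~\ref{main} hold.
\end{theoremA}

We do not prove the holonomy conjecture for all negatively curved metrics. Condition (a) is a real restriction, since Aravinda and Farrell found closed negatively curved manifolds that admit no metric satisfying it \cite{AF}.

The earlier work closest to ours is as follows. Brin showed that ergodicity holds for an open and dense set of negatively curved metrics \cite{Brin82}. Brin and Karcher \cite{BK} and Burns and Pollicott \cite{BP} treated even dimensions and dimension $7$ under pinching close to $1$. Ceki\'c, Lefeuvre, Moroianu and Semmelmann \cite{CLMS} showed that non-ergodicity produces flow-invariant tensors on $SM$, and studied these with the twisted Pestov identity of \cite{GPSU}. They reached pinching constants near $0.28$ in dimensions $4$ and $4m+2$, near $0.5$ in dimension $7$, and near $0.6$ in the other even dimensions and in dimension $134$. Zhang and Zhang \cite{ZZ} refined this approach to reach $1/4$. To our knowledge, no previous curvature criterion for these frame flows applies below quarter pinching, which is the range where the holonomy hypothesis matters.

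Our proofs follow the scheme of Spatzier and Visscher \cite{SV}. The conditional measures of an invariant measure along the fibers of $FM\to SM$ are either Haar measures, or they determine a measurable invariant section of an associated bundle. By Liv\v{s}ic regularity such a section is continuous, and so it reduces the structure group. In \cite{SV}, where $n$ is odd and not $7$, the topology of spheres forbids the reduction. In the other dimensions topology allows it, but forces the smaller group to fix an exterior form, as in \cite{CLMS}. This gives a flow-invariant form $u$, and the task is to find a geometric obstruction to $u$.

The new obstruction is the identity \eqref{sum}. The Pestov identity for $u$ involves the curvature of planes containing the direction of the geodesic. The Weitzenb\"ock formula for the normal horizontal derivatives of $u$ involves the curvature of the perpendicular planes. Neither curvature term has an evident sign. When the two formulas are added, the gradient terms cancel, and the curvature terms combine into the quadratic form of $\Rop$.

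The two ingredients are known. For the Pestov identity on the frame bundle see \cite{CLMSframe}, and for the role of $\Rop$ in the Bochner technique see \cite{GM}. Weitzenb\"ock and Lichnerowicz formulas are also combined in \cite{ZZ}, for spinor-valued polynomials in dimensions $7$ and $8$ under quarter pinching. Theorem~\ref{pinched} replaces the integral estimates of \cite{CLMS,ZZ} by a maximum principle of the kind used in Bochner vanishing theorems for holomorphic sections. Like the argument in \cite{CLMS}, it ends with a nearly K\"ahler structure.

\section{Preliminaries}

We fix notation and state the results that we use. All metrics are $C^\infty$. Throughout, $M$ is closed, connected and oriented, $n\geq4$, and the geodesic flow is Anosov.

\subsection{Frame flow}
Let $e_0,\dots,e_{n-1}$ be the standard basis of $\R^n$, and let $\R^{n-1}=e_0^\perp$. Indices $a,b$ run from $0$ to $n-1$, and indices $i,j$ run from $1$ to $n-1$. A frame $p\in FM$ is an orientation-preserving isometry $\R^n\to T_xM$. The map $\pi(p)=pe_0$ makes $FM$ a principal $SO(n-1)$-bundle over $SM$.

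For $y\in\R^n$, let $B(y)$ be the horizontal vector field on $FM$ whose value at $p$ projects to $py$, and put $B_a=B(e_a)$. The frame flow $F^t$ is generated by $B_0$. For $A\in\so(n)$, let $A^*$ be the vertical field given by $A^*h(p)=\frac{d}{dt}\big|_{t=0}h(p\exp tA)$. All these fields preserve the smooth measure on $FM$, so they are skew-symmetric for its $L^2$ product $(\cdot,\cdot)$. The structure equations \cite[Chapter III]{KN} read
\begin{equation}\label{structure}
[A^*,B(y)]=B(Ay),\qquad [B_a,B_b]=-R(e_a,e_b)^*.
\end{equation}
Here $R(e_a,e_b)\in\so(n)$ is the curvature tensor written in the frame $p$, with the convention $K_{ab}=\ip{R(e_a,e_b)e_b}{e_a}$.

We identify $e_a\wedge e_b$ with the element $E_{ab}\colon y\mapsto\ip{y}{e_b}e_a-\ip{y}{e_a}e_b$ of $\so(n)$. The $E_{ab}$ with $a<b$ form an orthonormal basis. The curvature operator at $p$ is the symmetric endomorphism of $\so(n)$ given by $\Rop E_{ab}=R(e_a,e_b)$.

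\subsection{Invariant forms}
Let $N\to SM$ be the bundle with fibers $N_v=v^\perp$. A section of $\Lambda^rN$ is the same as a map $u\colon FM\to\Lambda^r\R^{n-1}$ with
\begin{equation}\label{equiv}
u(ph)=h^{-1}u(p)\qquad\text{for }h\in SO(n-1).
\end{equation}
We call $u$ an \textit{invariant $r$-form} if it is smooth, $B_0u=0$, and $0<r<n-1$. An invariant form has constant norm, because the geodesic flow is transitive. For these $r$ the group $SO(n-1)$ fixes no nonzero element of $\Lambda^r\R^{n-1}$. So by \eqref{equiv}, \textit{an invariant form that is constant on one fiber of $\pi$ vanishes identically.}

\subsection{Equilibrium measures}
An \textit{equilibrium measure} for a flow and a potential $\varphi$ is an invariant probability measure $\mu$ that maximizes $h_\mu+\int\varphi\,d\mu$. For the geodesic flow, each H\"older potential has a unique equilibrium measure. It has full support and local product structure, and it is Bernoulli \cite{BR,Leplaideur,Ratner}. We call these measures \textit{Gibbs measures}. Liouville measure is one of them.

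A \textit{lift} of a Gibbs measure $\hat\mu$ is an $F^t$-invariant probability measure that projects to $\hat\mu$. The \textit{Haar lift} is the one whose conditional measures on the fibers of $\pi$ are Haar measures. Since $F^t$ is isometric on fibers, it adds no entropy. Hence the equilibrium measures for $\varphi\circ\pi$ are exactly the lifts of the equilibrium measure for $\varphi$; see \cite[Lemma 3.1]{SV} and its proof.

\subsection{Regularity}
We need three regularity theorems. The third is not used for Theorem~\ref{main}.

\begin{theorem}[{\cite{GS}, \cite[Theorem 3.4]{SV}}]\label{livsic}
Suppose that the geodesic flow lifts to a smooth flow of unitary automorphisms of a Hermitian vector bundle over $SM$. Let $\hat\mu$ be a Gibbs measure. Then a measurable unit section that is invariant $\hat\mu$-almost everywhere agrees almost everywhere with a continuous invariant section.
\end{theorem}

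\begin{theorem}[{\cite{Brin75}, \cite[Section 3]{Lefeuvre}}]\label{subbundle}
If $F^t$ is not ergodic for the smooth measure, then $FM\to SM$ has a smooth $F^t$-invariant principal subbundle whose structure group is a proper closed subgroup of $SO(n-1)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 4.1]{GPSU}}]\label{finite}
Let $M$ be negatively curved, and let $E\to M$ be a Hermitian bundle with a unitary connection. Let $u$ be a smooth section of the pullback of $E$ to $SM$ that is parallel along the orbits of the geodesic flow. Then the maps $u\colon S_xM\to E_x$ are polynomials of uniformly bounded degree.
\end{theorem}

\section{From invariant measures to invariant forms}

We begin with the dichotomy of \cite{SV}, which we phrase in terms of the Fourier coefficients of the conditional measures.

\begin{lemma}\label{dichotomy}
If some Gibbs measure has a lift other than its Haar lift, then $F^t$ is not ergodic for the smooth measure.
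\end{lemma}

\begin{proof}
Let $\nu=\int\nu_v\,d\hat\mu(v)$ be such a lift. For a nontrivial irreducible unitary representation $W$ of $SO(n-1)$ and $w\in W$, put
\[
s(v)=\int_{\pi^{-1}(v)}[p,w]\,d\nu_v(p).
\]
This is a measurable section of the associated bundle $FM\times_{SO(n-1)}W$. It is invariant almost everywhere, by uniqueness of conditional measures. If all such sections vanished almost everywhere, then almost every $\nu_v$ would be Haar measure by the Peter--Weyl theorem. So one of them does not vanish, and its norm is almost everywhere a positive constant by ergodicity of $\hat\mu$.

Theorem~\ref{livsic} now gives a continuous invariant unit section. We view it as an equivariant map $FM\to W$. It is constant along the orbits of $F^t$, and it is nonconstant because $W$ has no nonzero fixed vector. As the smooth measure has full support, it is not ergodic.
\end{proof}

\begin{lemma}\label{consequences}
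If $F^t$ is ergodic for the smooth measure, then all the conclusions of Theorem~\ref{main} hold.
\end{lemma}

\begin{proof}
Let $\hat\mu$ be a Gibbs measure and $\mu$ its Haar lift, which has full support. By Lemma~\ref{dichotomy}, $\mu$ is the only lift. This gives uniqueness of equilibrium measures. The normalized restriction of $\mu$ to an invariant set of positive measure is again a lift, because $\hat\mu$ is ergodic. Hence $\mu$ is ergodic.

It follows that each eigenspace of $F^t$ in $L^2(\mu)$ is a line, on which $SO(n-1)$ acts by a character. This character is trivial since $n\geq4$. So eigenfunctions descend to $SM$, where they are constant, and $\mu$ is weakly mixing. By a theorem of Rudolph \cite{Rudolph}, a weakly mixing compact group extension of a Bernoulli shift is Bernoulli. We apply this to each $F^t$ with $t\neq0$. The smooth measure is included, being the Haar lift of Liouville measure.
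\end{proof}

\subsection{Reductions of the structure group}
The restriction of $FM$ to a sphere $S_xM$ is the oriented frame bundle of that sphere. Its reductions are limited by work of Adams, Leonard, and \v{C}adek and Crabb, which we use in the following form.

\begin{theorem}[{\cite[Section 3]{CLMS}, \cite[Section 3]{CLMSsurvey}}]\label{topology}
Suppose that the structure group of $\mathbb S^{n-1}$ reduces to a proper closed connected subgroup $H$ of $SO(n-1)$. Then $H$ is conjugate into one of the following groups:
\begin{enumerate}
\item $SO(r)\times SO(n-1-r)$, where $n$ is even and $1\leq r\leq(n-2)/2$, with $r=1$ if $n\equiv2\pmod 4$;
\item $U(3)$, where $n=7$;
\item $G_2$, where $n=8$;
\item the image of $E_7$ under the adjoint representation, where $n=134$.
\end{enumerate}
\end{theorem}

The last case is also dealt with in \cite{ZZ}. We include a short argument.

\begin{lemma}\label{E7}
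Case (4) does not occur.
\end{lemma}

\begin{proof}
In that case the clutching map $\mathbb S^{132}\to SO(133)$ factors, up to homotopy, through a smooth map to the simply connected group $E_7$. This group is a $2$-connected closed manifold of dimension $133$, so the map misses a point $o$. By duality, for every coefficient group,
\[
H^l(E_7\smallsetminus\{o\})\cong H_{133-l}(E_7,o)=0\qquad\text{for }l\geq131.
\]
The Stiefel manifold $SO(133)/SO(131)$ is $130$-connected, so every map to it from $E_7\smallsetminus\{o\}$ is null-homotopic. Thus the clutching map deforms into $SO(131)$, and $\mathbb S^{133}$ has two independent vector fields. This is impossible since $133\equiv1\pmod4$ \cite{Adams}.
\end{proof}

\begin{lemma}\label{forms}
If the conclusions of Theorem~\ref{main} fail for $M$, then a connected finite Riemannian cover of $M$ has an invariant $r$-form $u$ of norm one. If $n\neq7,8$, we may take all values of $u$ to be decomposable. If $n=4$ or $n\equiv2\pmod4$, we may take $r=1$.
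\end{lemma}

\begin{proof}
By Lemma~\ref{consequences} and Theorem~\ref{subbundle}, there is a smooth invariant subbundle $Q$ with a proper structure group $H$. Let $H^0$ be the identity component. A component of $Q/H^0$ is a finite cover of $SM$. Since the fibers of $SM\to M$ are simply connected, it is the unit tangent bundle of a finite cover of $M$. Passing to this cover, we may assume that $H$ is connected.

Now restrict $Q$ to one sphere and apply Theorem~\ref{topology} and Lemma~\ref{E7}. In case (1), $H$ fixes the volume element of an $r$-plane. In cases (2) and (3) it fixes a nonzero $2$-form or $3$-form. Call this element $w$, scale it to norm one, and set $u(qh)=h^{-1}w$ for $q\in Q$ and $h\in SO(n-1)$.
\end{proof}

The hypotheses of our three theorems pass to connected finite covers. In their proofs we therefore assume that $u$ is defined over $M$ itself.

\section{Frame flows and the curvature operator}

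Let $\varepsilon_i$ and $\iota_i$ denote exterior and interior multiplication by $e_i$ on $\Lambda^*\R^{n-1}$. They are adjoint to each other, and $\iota_j\varepsilon_i+\varepsilon_i\iota_j=\delta_{ij}$. For an invariant form $u$, put
\[
Du=\sum_i\varepsilon_iB_iu,\qquad D^*u=-\sum_i\iota_iB_iu.
\]

\begin{lemma}\label{identity}
Every invariant form $u$ satisfies
\begin{align}
\sum_i\|B_iu\|^2&=\sum_i\big((\Rop E_{i0})^*u,\,E_{i0}^*u\big),\label{pestov}\\
\|Du\|^2+\|D^*u\|^2&=\sum_{a<b}\big((\Rop E_{ab})^*u,\,E_{ab}^*u\big).\label{sum}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{structure}, we have $[E_{i0}^*,B_0]=B_i$ and $[B_0,B_i]=(\Rop E_{i0})^*$. Since $B_0u=0$, these give
\[
B_iu=-B_0E_{i0}^*u,\qquad B_0B_iu=(\Rop E_{i0})^*u.
\]
Therefore
\[
\|B_iu\|^2=-(B_iu,B_0E_{i0}^*u)=(B_0B_iu,E_{i0}^*u)=\big((\Rop E_{i0})^*u,E_{i0}^*u\big).
\]
Summing over $i$ gives the Pestov identity \eqref{pestov}.

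The element $E_{ij}$ acts on $\Lambda^*\R^{n-1}$ by the skew-symmetric operator $S_{ij}=\varepsilon_i\iota_j-\varepsilon_j\iota_i$. Differentiating \eqref{equiv} gives $E_{ij}^*u=-S_{ij}u$. At each point,
\begin{align*}
|Du|^2&=\sum_i|B_iu|^2-\sum_{i,j}\ip{\varepsilon_i\iota_jB_iu}{B_ju},\\
|D^*u|^2&=\sum_{i,j}\ip{\varepsilon_j\iota_iB_iu}{B_ju}.
\end{align*}
We add these and integrate by parts. The operators $S_{ij}$ are constant and $S_{ji}=-S_{ij}$, so
\begin{align*}
\|Du\|^2+\|D^*u\|^2-\sum_i\|B_iu\|^2
&=-\sum_{i,j}(S_{ij}B_iu,B_ju)\\
&=\sum_{i<j}(S_{ij}[B_j,B_i]u,u)\\
&=\sum_{i<j}([B_j,B_i]u,-S_{ij}u)\\
&=\sum_{i<j}\big((\Rop E_{ij})^*u,E_{ij}^*u\big).
\end{align*}
Adding \eqref{pestov} yields \eqref{sum}.
\end{proof}

We rewrite the two right-hand sides. Fix $p\in FM$ and an orthonormal basis $\{w_\alpha\}$ of $\Lambda^r\R^{n-1}$. Define bivectors $\xi_\alpha\in\so(n)$ by
\[
\ip{\xi_\alpha}{A}=\ip{A^*u(p)}{w_\alpha}\qquad\text{for all }A\in\so(n),
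\]
and let $\xi_\alpha'$ be the orthogonal projection of $\xi_\alpha$ to $\R^{n-1}\wedge e_0$. Since $\Rop$ is symmetric, the integrands on the right of \eqref{pestov} and \eqref{sum} at $p$ are, respectively,
\begin{equation}\label{densities}
\sum_\alpha\ip{\Rop\xi_\alpha}{\xi_\alpha'}\qquad\text{and}\qquad\sum_\alpha\ip{\Rop\xi_\alpha}{\xi_\alpha}.
\end{equation}
These sums do not depend on the basis, so we may choose it separately at each $p$.

\subsection{Proof of Theorem~\ref{main} under condition (a)}
Suppose that the conclusions fail, and let $u$ be given by Lemma~\ref{forms}. The second sum in \eqref{densities} is a continuous nonpositive function on $FM$. By \eqref{sum} its integral is nonnegative. Hence $\ip{\Rop\xi_\alpha}{\xi_\alpha}=0$ for every $p$ and $\alpha$. The function
\begin{equation}\label{variation}
t\longmapsto\ip{\Rop(\xi_\alpha+t\xi_\alpha')}{\xi_\alpha+t\xi_\alpha'}
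\end{equation}
is nonpositive and vanishes at $t=0$. Its derivative there is zero, so $\ip{\Rop\xi_\alpha}{\xi_\alpha'}=0$.

Now \eqref{pestov} gives $B_iu=0$ for all $i$. Since also $B_0u=0$, the map $u$ is constant along every horizontal curve. The holonomy group is $SO(n)$, so any two frames are joined by such a curve. Thus $u$ is constant and hence zero, which contradicts $|u|=1$. \qed

\subsection{Proof of Theorem~\ref{main} under condition (b)}
The previous argument used the curvature hypothesis only on the bivectors in \eqref{variation}. We show that, for a suitable basis, each of them is a sum of two decomposable bivectors.

Since $n\neq7,8$, we may assume that $u$ takes values in the Grassmannian of unit decomposable $r$-vectors. Choose an orthonormal basis $f_1,\dots,f_{n-1}$ of $\R^{n-1}$ with $u(p)=f_1\wedge\dots\wedge f_r$, and let $\{w_\alpha\}$ be the induced basis of $\Lambda^r\R^{n-1}$. Each $A^*u(p)$ is tangent to the Grassmannian. So $\xi_\alpha=0$ unless $w_\alpha$ is obtained from $\pm u(p)$ by replacing one factor $f_i$, $i\leq r$, with some $f_j$, $j>r$. In that case \eqref{equiv} gives
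\[
\ip{\xi_\alpha}{A}=\mp\ip{Af_i}{f_j}\qquad\text{for }A\in\so(n-1).
\]
Hence $\xi_\alpha=y\wedge e_0\pm f_i\wedge f_j$ for some $y\in\R^{n-1}$, and
\[
\xi_\alpha+t\xi_\alpha'=(1+t)\,y\wedge e_0\pm f_i\wedge f_j.
\]
The proof under condition (a) now applies without change. \qed

\section{Pinched metrics, revisited}

In this section $M$ is negatively curved, and we regard an invariant form as a map $v\mapsto u(v)\in\Lambda^r(v^\perp)\subset\Lambda^rT_xM$. Then $v\mapsto u(-v)$ is invariant as well, and so are the even and odd parts of $u$. By Theorem~\ref{finite}, each part is the restriction to $SM$ of a smooth field of homogeneous polynomials $T_xM\to\Lambda^rT_xM$. Indeed, it suffices to multiply its spherical harmonic components by powers of $|v|^2$.

\begin{lemma}\label{linear}
Suppose that \eqref{three} holds, and let $u$ be an invariant $1$-form of norm one. Then $u(v)=Jv$ for a smooth endomorphism $J$ of $TM$.
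\end{lemma}

\begin{proof}
The even part of $u$ has constant norm. If it were nonzero, it would give an even unit tangent field on $\mathbb S^{n-1}$. As a self-map of the sphere, such a field is homotopic to the identity. It also factors through projective space and so has even degree. This is a contradiction, and hence $u$ is odd.

Let $k$ be the least degree of a field of homogeneous polynomials extending $u$. Then $k$ is odd, and we assume for a contradiction that $k\geq3$. Written in the frame $p$ and complexified, the extension is a polynomial map $U_p\colon\C^n\to\C^n$ with $U_{pg}(y)=g^{-1}U_p(gy)$ for $g\in SO(n)$. We use a dot for the complex bilinear product, and $\ip{\cdot}{\cdot}$ for the Hermitian product that is linear in the first variable. The identities
\begin{equation}\label{poly}
U_p(y)\cdot y=0,\qquad U_p(y)\cdot U_p(y)=(y\cdot y)^k,\qquad \sum_ay_a(B_aU)_p(y)=0
\end{equation}
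hold for real unit vectors $y$, and therefore for all $y\in\C^n$.

Let $\mathcal C=\{y\neq0: y\cdot y=0\}$ and $z=e_0+\mathrm{i}e_1$. Every point of $\mathcal C$ is a positive multiple of $gz$ for some $g\in SO(n)$. If $U_p(z)$ vanished for all $p$, then $U$ would be divisible by $y\cdot y$, contrary to the choice of $k$. We distinguish two cases.
\begin{enumerate}
\item If $z\wedge U_p(z)\neq0$ for some $p$, put $\Phi_p(y)=y\wedge U_p(y)$ and $d=k+1$.
\item Otherwise $U_p(z)\in\C z$ for all $p$. Put $\Phi_p=U_p$ and $d=k$.
\end{enumerate}
In both cases $\Phi_p$ is homogeneous of degree $d$. The function $W(p)=\Phi_p(z)$ is not identically zero, and $W(pg)=g^{-1}\Phi_p(gz)$.

The last identity in \eqref{poly} gives $(B_0+\mathrm{i}B_1)W=0$. Applying $B_0-\mathrm{i}B_1$ and using \eqref{structure}, we find
\[
(B_0^2+B_1^2)W=-\mathrm{i}[B_0,B_1]W=\mathrm{i}A^*W,\qquad A=R(e_0,e_1).
\]
Let $p$ be a maximum point of $|W|$ on $FM$. At this point,
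\begin{equation}\label{max}
0\geq\tfrac12(B_0^2+B_1^2)|W|^2\geq\Real\ip{\mathrm{i}A^*W}{W}.
\end{equation}

We compute the last term. By equivariance, $A^*W=(d\Phi_p)_z(Az)-AW$, where $A$ acts on bivectors as a derivation. The function $|\Phi_p(y)|^2/|y|^{2d}$ on the complex manifold $\mathcal C$ is maximal at $z$. Its complex-linear derivative in the tangent direction $Az$ therefore vanishes, which means that
\[
\frac{\ip{(d\Phi_p)_z(Az)}{W}}{|W|^2}=d\,\frac{\ip{Az}{z}}{|z|^2}.
\]
For a nonzero complex vector or bivector $w$, write $\lambda(w)=\Real\ip{\mathrm{i}Aw}{w}/|w|^2$. Then \eqref{max} becomes
\begin{equation}\label{weights}
d\,\lambda(z)\leq\lambda(W).
\end{equation}
For real orthonormal vectors $f,f'$ we have $\lambda(f+\mathrm{i}f')=-\ip{Af'}{f}$. In particular, $\lambda(z)=-K_{01}>0$.

In case (2), $\lambda(W)=\lambda(z)$, and \eqref{weights} gives $k\leq1$. In case (1), the first two identities in \eqref{poly} show that $U_p(z)=cz+c'(f+\mathrm{i}f')$, where $c'\neq0$ and $e_0,e_1,f,f'$ are orthonormal. So $W=c'z\wedge(f+\mathrm{i}f')$, and $\lambda(W)=\lambda(z)+\lambda(f+\mathrm{i}f')$. Now \eqref{weights} and \eqref{three} give
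\[
k|K_{01}|\leq|\ip{R(e_0,e_1)f'}{f}|<3|K_{01}|.
\]
Both cases contradict $k\geq3$.
\end{proof}

\subsection{Proof of Theorem~\ref{pinched}}
Berger's inequality \cite{Berger} states that $|R_{1234}|\leq\frac23(K_{\max}-K_{\min})$ at each point. Under pointwise $\delta$-pinching it gives \eqref{three} as soon as $\frac23(1-\delta)<3\delta$, that is, $\delta>2/11$.

Suppose that the conclusions of Theorem~\ref{main} fail. By Lemmas~\ref{forms} and~\ref{linear}, a finite cover of $M$ has an invariant $1$-form $u(v)=Jv$ of norm one. Since $Jv\perp v$ and $|Jv|=|v|$, the tensor $J$ is an orthogonal almost complex structure. Invariance says that $(\nabla_vJ)v=0$ for all $v$. Thus $J$ is nearly K\"ahler or, equivalently, its fundamental form is a Killing $2$-form. On a closed negatively curved manifold every Killing $2$-form is parallel \cite[Proposition 4.2]{BMS}. So the cover is K\"ahler, and the restricted holonomy group of $M$ lies in $U(n/2)$. \qed

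\subsection{Proof of Theorem~\ref{local}}
Suppose that the conclusions fail, and take $u$ from Lemma~\ref{forms}. Replacing $u$ by a multiple of its even or odd part, we may assume that it is a homogeneous polynomial in $v$ and still has norm one. After rescaling the metric, we identify a small ball $O\subset M$ with a ball in the hyperboloid model $\mathbb H^n\subset\R^{n,1}$.

In this model, a parallel normal field along a geodesic is a constant vector of $\R^{n,1}$. So the components of $u$ in a fixed basis of $\Lambda^r\R^{n,1}$ are constant along the geodesics of $O$. They are thus Killing tensors. In constant curvature, every Killing tensor is locally a polynomial in Killing vector fields \cite{Thompson}. Hence, after shrinking $O$, these components are polynomials in $x\wedge v\in\Lambda^2\R^{n,1}$.

Identify $F\mathbb H^n$ with the connected group $G=SO_0(n,1)$. Over $O$, the map $u\colon FM\to\Lambda^r\R^{n-1}$ is then a polynomial in the matrix entries, and so it extends to $G$. The equation $|u|^2=1$ holds on an open subset of $G$, and hence everywhere by analyticity. On a coset of a unipotent one-parameter subgroup, $u$ is a bounded polynomial in the parameter, so it is constant. These subgroups generate $G$, so $u$ is constant on $G$. In particular, the original form is constant on a fiber of $\pi$. It therefore vanishes, which contradicts $|u|=1$. \qed

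\end{document}
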